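\documentclass[10pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsthm,amsmath,amssymb,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{theoA}{Theorem A}
\newtheorem*{theoB}{Theorem B}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\DeclareMathOperator{\Span}{Span}
\DeclareMathOperator*{\Res}{Res}

\begin{document}
\title{On the irrationality of $p$-adic zeta values in short intervals}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that for each odd $s\ge3$ the $2$-adic zeta value $\zeta_2(j)$ is irrational for some odd $j$ between $s$ and $s+2\sqrt{s\log s}$. A theorem of Lai required an interval of length about $2s$. For every prime $p$ we obtain intervals of length $O_p(\sqrt{s\log s})$, and a lower bound for the number of linearly independent values in longer intervals. In particular, the odd $p$-adic zeta values up to $\zeta_p(s)$ span a $\Q$-space of dimension $\gg_p(s/\log s)^{2/3}$.

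The proofs use interpolation determinants attached to a Hankel matrix of $p$-adic Hurwitz zeta functions. Each term of a harmonic sum contributes a matrix of rank one, which keeps the denominators small.
\end{abstract}

\section{Introduction}

How far must one go beyond $s$ to find an irrational odd zeta value? For the Riemann zeta function, Zudilin \cite{Zud02} showed that the interval $[s+2,8s-1]$ suffices for every odd $s$. Much has happened since then in the Archimedean setting. Fischler \cite{Fis21} found $\gg\sqrt{s/\log s}$ linearly independent odd zeta values up to $\zeta(s)$, and Fauzan proved the irrationality of $\zeta(5)$ by means of Hankel determinants (see the account in \cite{FLSZ26}). According to \cite{Xia26}, a formal development released by OpenAI in December 2026 even gives the algebraic independence of the real odd zeta values. We have not examined that development, and we know of no $p$-adic counterpart.

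This paper concerns the $p$-adic question. The letters $p,q$ stand for primes, $v_p$ is the $p$-adic order, $|\cdot|$ is the usual absolute value and $\log$ is the real logarithm. Put $q_2=4$ and $q_p=p$ for odd $p$. For integers $j\ge2$ let $\zeta_p(j)=L_p(j,\omega^{1-j})$, with $L_p$ the Kubota--Leopoldt $L$-function and $\omega$ the Teichm\"uller character. This number is zero for even $j$.

The irrationality of $\zeta_2(3)$ and $\zeta_3(3)$ is due to Calegari \cite{Cal05}. That of $\zeta_2(5)$ is due to Calegari, Dimitrov and Tang, with another proof in \cite{LSZ25}. Lai and Sprang \cite{LS23} obtained $\gg_p\sqrt{s/\log s}$ irrational values up to $\zeta_p(s)$. For $p\ge5$, Lai, Lupu and Sprang \cite{LLS25} located one with $j\le p+p/\log p+5$. For intervals that start at an arbitrary point, the best result we have found in the literature is the following.

\begin{theoA}[Lai \cite{Lai23}]
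Let $s\ge0$ be an integer. Then $\zeta_2(j)\notin\Q$ for some odd $j$ with $s+3\le j\le3s+5$.
\end{theoA}

On linear independence one has the next result. See \cite{Lai24} for a refinement and \cite{KP26} for recent work on Hurwitz zeta values.

\begin{theoB}[Sprang \cite{Spr20}]
As $s\to\infty$ through odd integers,
\[\dim_\Q\Span_\Q\big(1,\zeta_p(3),\zeta_p(5),\dots,\zeta_p(s)\big)\ge\frac{1-o(1)}{2(1+\log2)}\log s.\]
\end{theoB}

For odd $s\ge3$, let $j(s)$ be the least odd $j\ge s$ such that $\zeta_2(j)$ is irrational. Theorem A gives $j(s)\le3s-8$ for $s\ge5$. We reduce the length of the interval to nearly its square root.

\begin{theorem}\label{thm1}
For every odd integer $s\ge3$ we have
\[j(s)\le s+2\sqrt{s\log s}.\]
For large $s$ the constant $2$ may be replaced by $1.55$. Moreover, $j(s)<\frac95(s-1)$ for every odd $s\ge5$.
\end{theorem}

This improves Theorem A for every odd $s\ge7$. For instance, one of $\zeta_2(7),\zeta_2(9)$ is irrational, and so is one of $\zeta_2(9),\zeta_2(11),\zeta_2(13)$. With unspecified constants, we can treat all primes and prove linear independence.

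\begin{theorem}\label{thm2}
For every prime $p$ there is a constant $c>0$ such that, for all integers $s\ge h\ge3$,
\begin{equation}\label{main}
\dim_\Q\Span_\Q\big(\{1\}\cup\{\zeta_p(j)\mid s\le j\le s+h,\ j\text{ odd}\}\big)
\ge c\min\left\{\frac{h^2}{s\log s},\ \frac{h}{(s\log^2s)^{1/3}}\right\}.
\end{equation}
In particular, for a suitable $C_p$, each interval $[s,s+C_p\sqrt{s\log s}]$ with $s\ge3$ contains an odd $j$ with $\zeta_p(j)\notin\Q$. Also, the dimension in Theorem B is $\gg_p(s/\log s)^{2/3}$.
\end{theorem}

\begin{theorem}\label{thm3}
Let $x\in\Q\cap(0,1)$ satisfy $|x|_p\ge q_p$, and let $\delta\in\{0,1\}$. Then \eqref{main} remains true, with $c=c(p,x)>0$, when the odd zeta values are replaced by the numbers
\[\omega(x)^{1-j}\zeta_p(j,x),\qquad s\le j\le s+h,\quad j\equiv\delta\pmod2.\]
\end{theorem}

For $p=2$ and $x=1/4$ the factor $\omega(x)^{1-j}$ is rational. So the intervals in the two theorems of \cite{Lai23} on $\zeta_2(j,1/4)$ also shrink to length $O(\sqrt{s\log s})$.

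One expects that $j(s)=s$ for all odd $s\ge3$. We do not prove this, nor that $j(s)-s$ is bounded; see Remark \ref{limit}.

\subsection{An outline of the proofs}

Let $f_j(t)$ be a $p$-adic Hurwitz zeta function of weight $j$. If the zeta values in an interval of weights are rational, then the Hankel matrix $(f_{a+i+m}(t))_{m<\mu,\,i<w}$ has $\alpha$ rational Taylor coefficients at every integer, where $\mu+w+\alpha$ is about the length of the interval. From these coefficients at $-n,\dots,n$ we form a nonzero rational determinant $\Delta_n$.

By analyticity, $v_p(\Delta_n)\gg\mu\alpha^2n^2$. The harmonic sums put a prime $q$ into the denominators to a power of about $a$, and an estimate row by row would cost about $a\mu\alpha n^2$. However, the matrix $(z^{-a-i-m})_{m,i}$ has rank one. This lowers the cost to about $a\alpha n^2\log\mu$. The product formula then gives a contradiction once $\mu\alpha$ is large compared with $a\log\mu$, and Theorem \ref{thm1} follows.

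For Theorems \ref{thm2} and \ref{thm3} we add rows that remove the irrational parts and the poles. By the same rank one property, one set of conditions removes the poles for all $m$ at once. We also add columns coming from the functions $f_j(dt)$, which involve no new constants.

Several ingredients are borrowed. Volkenborn integrals of rational functions are used as in \cite{Spr20,Lai23}. Interpolation determinants are due to Laurent \cite{Lau94}, and the use of Hankel determinants follows Zudilin \cite{Zud17} and Fauzan. Cancelling harmonic sums at a cost only logarithmic in the weight is an idea of Fischler \cite{Fis21}. Dilations were used for elimination in \cite{FSZ19}. Our nonvanishing lemma is a difference analogue of Shidlovskii's lemma; related arguments appear in \cite[\S5]{FLSZ26} and \cite[\S4]{Li26}.

\section{Preliminaries}

\subsection{Volkenborn integrals}

Call a power series $A(y)=\sum_la_ly^l$ over $\Q_p$ \emph{restricted} if $a_l\to0$. Its Volkenborn integral
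\[\int_{\Z_p}A(y)\,\mathrm dy=\lim_{\nu\to\infty}p^{-\nu}\sum_{0\le y<p^\nu}A(y)\]
exists and has $p$-adic order at least $\min_lv_p(a_l)-1$. We shall use the standard identities \cite[Chapter 5]{Rob00}
\begin{equation}\label{volk}
\int_{\Z_p}\big(A(y+1)-A(y)\big)\,\mathrm dy=A'(0),\qquad\int_{\Z_p}\binom yl\,\mathrm dy=\frac{(-1)^l}{l+1}.
\end{equation}

\begin{lemma}\label{Lem_volk}
Let $A$ be a polynomial of degree at most $g$ with $A(\Z_p)\subset\Z_p$. For every $i\ge0$,
\[v_p\Big(\int_{\Z_p}A^{(i)}(y)\,\mathrm dy\Big)\ge-(i+1)\frac{\log(g+1)}{\log p}.\]
\end{lemma}

\begin{proof}
Such polynomials are the $\Z_p$-combinations of the $\binom yl$ with $l\le g$. The derivative of $\binom yl$ is $\sum_{b=1}^l\frac{(-1)^{b-1}}b\binom y{l-b}$. Apply this formula $i$ times and then use \eqref{volk}.
\end{proof}

\subsection{The $p$-adic Hurwitz zeta functions}

Fix a finite nonempty set $X\subset\Q\cap(0,1)$ with $v_p(x)<0$ for all $x\in X$, and fix signs $\chi(x)=\pm1$. Let $D$ be the least common denominator of $X$. For $j\ge2$ and $t\in\Z_p$ put
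\[f_j(t):=\frac1{j-1}\sum_{x\in X}\chi(x)\int_{\Z_p}\frac{\mathrm dy}{(t+x+y)^{j-1}},\qquad\xi_j:=f_j(0),\qquad F_j(t):=f_j(t)-\xi_j.\]
Expanding the integrand in powers of $(t+y)/x$ shows that $F_j$ is a restricted power series. Expanding it in powers of $t$ gives
\begin{equation}\label{taylor}
F_j(t)=\sum_{\lambda\ge1}\binom{-j}\lambda\xi_{j+\lambda}t^\lambda.
\end{equation}
By \eqref{volk} we have $F_j(t)-F_j(t+1)=g_j(t)$, where $g_j(t):=\sum_{x\in X}\chi(x)(t+x)^{-j}$. Hence for $c\in\Z$,
\begin{equation}\label{shift}
F_j(c+T)=F_j(T)-G_{j,c}(T),\qquad
G_{j,c}(T):=\begin{cases}\sum_{l=0}^{c-1}g_j(l+T)&\text{if }c\ge0,\\[2pt]-\sum_{l=c}^{-1}g_j(l+T)&\text{if }c<0.\end{cases}
\end{equation}

Extend $\omega$ multiplicatively to $\Q_p^\times$ by $\omega(p)=p$. For $|x|_p\ge q_p$, the $p$-adic Hurwitz zeta function satisfies
\[\frac1{j-1}\int_{\Z_p}\frac{\mathrm dy}{(x+y)^{j-1}}=\omega(x)^{1-j}\zeta_p(j,x),\qquad\zeta_p(j,1-x)=\zeta_p(j,x).\]
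Furthermore $\zeta_p(j)=q_p^{-1}\sum_b\omega(b)^{1-j}\zeta_p(j,b/q_p)$, the sum being over $0<b<q_p$ with $p\nmid b$. See \cite[Chapter 11]{Coh07} or \cite[\S2.3]{Lai23}.

\begin{lemma}\label{Lem_values}
Let $j\ge2$.
\begin{enumerate}
\item[(1)] If $X=\{b/q_p\mid0<b<q_p,\ p\nmid b\}$ and $\chi=1$, then $\xi_j=q_p^j\zeta_p(j)$.
\item[(2)] If $p=2$, $X=\{1/2\}$ and $\chi=1$, then $\xi_j=2^j\zeta_2(j)$.
\item[(3)] If $|x|_p\ge q_p$, $X=\{x,1-x\}$, $\chi(x)=1$ and $\chi(1-x)=(-1)^{\delta+1}$, then
$\xi_j=(1+(-1)^{j-\delta})\,\omega(x)^{1-j}\zeta_p(j,x)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Parts (1) and (3) follow from the formulas above and $\omega(1-x)=-\omega(x)$. Part (2) follows from (1) and the identity $\int_{\Z_2}A(y)\,\mathrm dy=\frac12\int_{\Z_2}(A(2y)+A(2y+1))\,\mathrm dy$.
\end{proof}

\subsection{Divided differences of binomial polynomials}

Write $Q[z_0,\dots,z_\lambda]$ for the divided difference of order $\lambda$ of a polynomial $Q$, with repeated nodes allowed. The $\lambda$-th Taylor coefficient at $c$ of the polynomial part of $Q(t)/(t-z)^j$ is the divided difference with $j$ nodes $z$ and $\lambda+1$ nodes $c$. The case $j=0$ gives the Taylor coefficients of $Q$.

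\begin{lemma}\label{Lem_binom}
Let $Q(t)=\binom te$ and $\beta=Q[z_0,\dots,z_\lambda]$, where all $z_i\in B^{-1}\Z\cap[-Z,Z]$ for some positive integers $B,Z$. Then:
\begin{enumerate}
\item[(1)] $v_q(\beta)\ge-\sum_{\nu\ge1}\min\{\lambda,\lfloor e/q^\nu\rfloor\}$ if $q\nmid B$;
\item[(2)] $v_q(\beta)\ge-2e\,v_q(B)$ if $q\mid B$;
\item[(3)] $|\beta|\le2^{Z+2e}$.
\end{enumerate}
\end{lemma}

\begin{proof}
The Leibniz rule for divided differences gives
\[e!\,\beta=\sum_{-1=l_0<l_1<\dots<l_{\lambda+1}=e}\ \prod_{i=0}^\lambda\ \prod_{l_i<l<l_{i+1}}(z_i-l).\]
This implies (2), and also $|\beta|\le\binom e\lambda\binom{Z+e-1}e$, which gives (3). For (1), put $e_i=l_{i+1}-l_i-1$. The $i$-th inner product is divisible by $e_i!$ in $\Z_q$. Since
\[e+1=\sum_i(e_i+1)\le q^\nu\Big(\lambda+1+\sum_i\lfloor e_i/q^\nu\rfloor\Big),\]
we have $\lfloor e/q^\nu\rfloor-\sum_i\lfloor e_i/q^\nu\rfloor\le\min\{\lambda,\lfloor e/q^\nu\rfloor\}$. Now sum over $\nu$.
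\end{proof}

\section{Auxiliary functions and linear forms}

Fix positive integers $a\ge2$, $\mu$, $w$, $\alpha$, $M$, and put
\[\sigma:=a+w+\mu-2,\qquad S:=\sigma+\alpha-1,\qquad r:=\dim_\Q\Span_\Q(1,\xi_{a+1},\dots,\xi_S).\]
The integer $n$ will tend to infinity, and $K:=\alpha(2n+1)$. In Sections 3--6 the symbols $O$ and $o$ may depend on all the fixed data. By contrast, $C$ denotes constants that depend only on $p$ and $X$. Unless stated otherwise, the indices range over
\[0\le m<\mu,\qquad0\le i<w,\qquad1\le d\le M,\qquad0\le\lambda<\alpha,\qquad-n\le c\le n.\]

\begin{definition}
Let $\mathbf F(t)$ be the $\mu\times wM$ matrix with entry $F_{a+i+m}(dt)$ in row $m$ and column $(d,i)$. For vectors of polynomials $P=(P_m)$ and $Q=(Q_{d,i})$ over $\Q$, put
\[R:=P+\mathbf FQ,\qquad J_{m,c,\lambda}(P,Q):=\frac{R_m^{(\lambda)}(c)}{\lambda!}.\]
\end{definition}

There are $\mu K$ linear forms $J_{m,c,\lambda}$. Choose a basis $\eta_0=1,\eta_1,\dots,\eta_{r-1}$ of the span defining $r$. By \eqref{taylor} there are polynomials $\pi_{j,\rho}\in\Q[T]$ such that
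\[F_j(T)\equiv\sum_{\rho<r}\eta_\rho\pi_{j,\rho}(T)\pmod{T^\alpha}\qquad(a\le j\le\sigma).\]
We treat two cases side by side.

\medskip\noindent\textbf{Case I.} Here $p=2$, $X=\{1/2\}$, $\chi=1$, $M=1$, $w\le3\mu$, and we assume $r=1$. Put $\theta:=\mu/(\mu+w)\ge1/4$ and $\mathcal M_n:=\Q[t]^w$.

\medskip\noindent\textbf{Case II.} Here the data are arbitrary. Let $\mathcal M_n$ be the set of $Q\in\Q[t]^{wM}$ such that
\begin{align}
\sum_{d,i}Q_{d,i}(c+T)\,\pi_{a+i+m,\rho}(dT)&\equiv0\pmod{T^\alpha}&&\text{for all }m,\ c\text{ and }1\le\rho<r,\label{aux1}\\
\sum_iQ_{d,i}\Big(\frac{l-x+T}d\Big)\,T^{w-1-i}&\equiv0\pmod{T^\sigma}&&\text{for all }d,\ x\in X\text{ and }l\in\Z,\ |l|\le dn.\label{aux2}
\end{align}
We call the coefficients required to vanish in \eqref{aux1} and \eqref{aux2} the \emph{auxiliary forms}. In Case I there are none.

\medskip
In both cases $\mathcal M_n$ is a $\Q[t]$-module, contained in $\mathcal M_{n-1}$ with codimension $O(1)$. If $Q(t)\in\mathcal M_n$, then $Q(t+1)\in\mathcal M_{n-1}$. Let
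\[E_{n,k}:=\{(P,Q)\mid Q\in\mathcal M_n,\text{ all entries of $P$ and $Q$ have degree}<k\}.\]

In Case I the forms $J_{m,c,\lambda}$ are rational by \eqref{shift}, and we put $J^*=J$. In Case II let $J^*_{m,c,\lambda}$ be the coefficient of $T^\lambda$ in
\[P_m(c+T)+\sum_{d,i}\Big(Q_{d,i}(c+T)\,\pi_{a+i+m,0}(dT)-\big[Q_{d,i}(c+T)\,G_{a+i+m,dc}(dT)\big]_+\Big),\]
where $[\,\cdot\,]_+$ is the polynomial part. This is a rational linear form.

\begin{lemma}\label{Lem_rational}
If $Q\in\mathcal M_n$, then $J_{m,c,\lambda}(P,Q)=J^*_{m,c,\lambda}(P,Q)$.
\end{lemma}

\begin{proof}
Only Case II needs a proof. By \eqref{shift} and \eqref{aux1}, it is enough to see that for each $d$ the rational function $\sum_iQ_{d,i}(c+T)G_{a+i+m,dc}(dT)$ has no pole. With $t=c+T$, it is a signed sum of functions
\[\sum_iQ_{d,i}(t)(dt-l+x)^{-a-i-m},\qquad x\in X,\ |l|\le dn.\]
These are polynomials by \eqref{aux2}, because $a+m+w-1\le\sigma$.
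\end{proof}

\begin{lemma}\label{Lem_zero}
There is a constant $\gamma_0>0$, independent of $n$ and $k$, with the following property for large $n$. If $\dim E_{n,k}\le\mu K-\gamma_0$, then the forms $J_{m,c,\lambda}$ have no common nonzero zero in $E_{n,k}$.
\end{lemma}

\begin{proof}
Let $(P,Q)\ne0$ be such a zero, so that $R$ vanishes to order $\alpha$ at $-n,\dots,n$. From $\mu k\le\dim E_{n,k}$ we get $k\le K$. Thus $Q=0$ would force $P=0$, and so $Q\ne0$.

The matrix $\Gamma(t):=\mathbf F(t)-\mathbf F(t+1)$ has entries $\sum_{l=0}^{d-1}g_{a+i+m}(dt+l)$. These are rational functions of negative degree with poles in $(-1,0)$. Define a semilinear operator on $\Q(t)^{\mu}\oplus\Q(t)^{wM}$ by
\[\tau(A,B):=\big(A(t+1)-\Gamma(t)B(t+1),\ B(t+1)\big),\]
and write $\tau^l(P,Q)=(P^{[l]},Q^{[l]})$. Then
\begin{equation}\label{Rshift}
Q^{[l]}(t)=Q(t+l),\qquad R(t+l)=P^{[l]}(t)+\mathbf F(t)Q^{[l]}(t).
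\end{equation}
Let $\mathcal N$ be the $\Q(t)$-span of all the $\tau^l(P,Q)$, and let $g=\dim\mathcal N\le\mu+wM$. The vectors with $0\le l<g$ form a basis of $\mathcal N$.

A subspace of $\Q(t)^b$ that is stable under $t\mapsto t+1$ has a basis of constant vectors. Indeed, its reduced echelon basis is unique, hence invariant under the shift. So the projection of $\mathcal N$ to the second summand is $U\otimes\Q(t)$, and its intersection with the first summand is $U'\otimes\Q(t)$, for subspaces $0\ne U\subset\Q^{wM}$ and $U'\subset\Q^\mu$.

We claim that $U'=\Q^\mu$. Otherwise, take a nonzero rational row vector $y=(y_m)$ annihilating $U'$, a nonzero $u\in U$, and $A$ with $(A,u)\in\mathcal N$. As $\tau(A,u)-(A,u)$ lies in the first summand, the rational function $\phi=yA$ satisfies
\[\phi(t+1)-\phi(t)=y\,\Gamma(t)\,u.\]
Let $x_0=\min X$, and let $d$ be maximal such that some $u_{d,i}\ne0$. The principal part of the right-hand side at $-x_0/d$ is
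\[\chi(x_0)\,z^{-a}\Big(\sum_my_mz^{-m}\Big)\Big(\sum_iu_{d,i}z^{-i}\Big)\ne0,\qquad z=dt+x_0.\]
So the right-hand side has exactly one pole in $-x_0/d+\Z$. But $\phi(t+1)-\phi(t)$ has either no pole or at least two poles in each coset of $\Z$, as one sees from the extreme poles of $\phi$ in that coset. This proves the claim. Hence $g=\mu+\dim U$.

The $\Q[t]$-module $\mathcal M':=\mathcal M_{n-g}\cap(U\otimes\Q(t))$ contains $Q^{[0]},\dots,Q^{[g-1]}$, so it is free of rank $\dim U$. Choose a basis $(B_\nu)$ whose degrees $\delta_\nu$ have minimal sum. Its leading coefficient vectors are then linearly independent. Therefore $Q^{[l]}=\sum_\nu b_{\nu,l}B_\nu$ with polynomials $b_{\nu,l}$ of degree less than $k-\delta_\nu$. Every $B_\nu$ occurs in some $Q^{[l]}$, so $\delta_\nu<k$. It follows that $\sum_\nu(k-\delta_\nu)$ is the dimension of the part of $\mathcal M'$ of degree less than $k$.

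Let $W(t)$ be the $g\times g$ determinant whose $l$-th column consists of $P^{[l]}$ and the $b_{\nu,l}$. It is a nonzero rational function. It has $O(1)$ poles counted with multiplicity, none of them an integer, and
\[\deg W\le\mu k+\sum_\nu(k-\delta_\nu)\le\dim E_{n-g,k}\le\dim E_{n,k}+O(1).\]
By \eqref{Rshift}, row operations with analytic coefficients turn the first $\mu$ rows into $(R_m(t+l))_l$. So $W$ vanishes to order at least $\mu\alpha$ at each integer of $[-n+g,n-g]$. Counting zeros gives $\mu K\le\dim E_{n,k}+O(1)$, which is false if $\gamma_0$ is large enough.
\end{proof}

From now on $k$ is the largest integer with $\dim E_{n,k}\le\mu K-\gamma_0$, and $N:=(\mu+wM)k$. Then
\[\dim E_{n,k}=\mu K-O(1),\qquad k\le K.\]
In Case I this means that $k=\theta K-O(1)$. In Case II, counting the auxiliary forms gives
\begin{equation}\label{k0}
N\le wMk_0,\qquad\text{where }k_0:=\frac{r\mu\alpha+|X|\sigma M^2}{wM}\,(2n+1)\ge\max\{k,2n+1\}.
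\end{equation}

\begin{definition}
Consider the $N$-dimensional space of all $(P,Q)$ of degree less than $k$. Choose $N-\dim E_{n,k}$ linearly independent auxiliary forms on it. By Lemmas \ref{Lem_rational} and \ref{Lem_zero}, we may complete them to a basis of the dual space with some of the $J^*_{m,c,\lambda}$. Let
\[\Delta_n\in\Q^\times\]
be the determinant of the following matrix. Its rows are these $N$ forms. Its columns are indexed by the vectors $(P,Q)$ with a single nonzero entry, equal to $\binom te$ with $0\le e<k$.
\end{definition}

The value of $\Delta_n$ is unchanged if each $\binom te$ is replaced by another polynomial with leading term $t^e/e!$. It is also unchanged if $J^*$ is replaced by $J$, since $J-J^*$ is a $\Q_p$-combination of the chosen auxiliary forms by Lemma \ref{Lem_rational}.

In Case II, the definitions and the first paragraph of \S2.3 give the following description of the matrix.
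\begin{itemize}
\item[$(*)$] Each entry is a sum of $O(n)$ terms. Each term is the product of a rational number, taken from a finite set independent of $n$, and a divided difference of $\binom te$ of order at most $S$. The nodes lie in $(dD)^{-1}\Z\cap[-n-1,n+1]$, where $d\le M$ depends only on the column.
\end{itemize}

\section{Arithmetic properties of the determinants}

Put $H_b:=\sum_{l=1}^b1/l$ and $H^*_b:=\sum_{l=1}^b1/(2l-1)$. For real $y$ write $y_+=\max\{y,0\}$.

\begin{lemma}\label{Ari_I}
In Case I we have
\[\sum_{q\ne2}v_q(\Delta_n)\log q\ge-\big(2\theta\mu\alpha^2H_{\alpha-1}+2\sigma\alpha H^*_\mu+o(1)\big)n^2.\]
\end{lemma}

\begin{proof}
Let $D_0$ be a common denominator of the coefficients of the $\pi_{j,0}$. Put $y_0:=2n/(2\mu+1)$ and
\[A(y):=(\mu+w)\sum_{l=1}^{\alpha-1}(k-ly)_++\sigma\alpha\sum_{l=1}^\mu\big(2n+1-(2l-1)y\big)_+.\]
We first show that, for large $n$,
\begin{equation}\label{largeq}
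v_q(\Delta_n)\ge-A(q)\qquad\text{if }q>y_0.
\end{equation}
Such a prime satisfies $q\nmid2D_0$ and $q^2>K$. Let $\Lambda=\Z_q[T]/(T^\alpha)$. Multiply each basis polynomial $\binom te$ by $q^{\min\{\alpha-1,\lfloor e/q\rfloor\}}$. By Lemma \ref{Lem_binom}(1), its expansion at every integer then lies in $\Lambda$. The total exponent of $q$ used here is the first term of $A(q)$.

Fix $c$. By \eqref{shift}, the matrix $\mathbf F(c+T)$ is, modulo $T^\alpha$, a matrix over $\Lambda$ plus a signed sum of matrices
\[\big(z^{-a-i-m}\big)_{m,i}=z^{-\sigma}\big(z^{\mu-1-m}\cdot z^{w-1-i}\big)_{m,i},\qquad z=T+l+\tfrac12.\]
Here $|2l+1|$ runs once through the positive odd integers below $2|c|$. If $q\nmid2l+1$, then $z$ is a unit of $\Lambda$. If $q\mid2l+1$, then $v_q(2l+1)=1$, so $z^{-\sigma}\Lambda$ contains $\Lambda$ with index $q^{\sigma\alpha}$. Thus, for every rescaled column, $R(c+T)$ lies in the lattice
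\[\mathcal L_c:=\Lambda^\mu+\sum_{l:\ q\mid2l+1}z^{-\sigma}\Lambda\cdot(z^{\mu-1-m})_m.\]
We have $[\mathcal L_c:\Lambda^\mu]\le q^{\sigma\alpha N_c}$, where $N_c$ counts the positive odd multiples of $q$ below $2|c|$. Since $(2\mu+1)q>2n$,
\[\sum_cN_c=\sum_{l=1}^\mu\big(2n+1-(2l-1)q\big)_+.\]
Project $\bigoplus_c\mathcal L_c$ to the $N$ chosen rows. The image contains all the rescaled columns, and it contains $\Z_q^N$ with index at most $q^{\sigma\alpha\sum_cN_c}$. This proves \eqref{largeq}.

Next let $2<q\le y_0$, and put $L_q=\lfloor\log K/\log q\rfloor$. By Lemma \ref{Lem_binom}(1) and \eqref{shift}, an entry in row $(m,c,\lambda)$ has order at least $-\lambda L_q$ in a $P$-column. In a $Q$-column its order is at least $-(\lambda+\sigma)L_q-v_q(D_0)$. Hence
\[v_q(\Delta_n)\ge-BL_q-Nv_q(D_0),\qquad B:=\tfrac12(\alpha-1)\mu K+\sigma wk.\]
The prime number theorem and \eqref{largeq} now give
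\[-\sum_{q\ne2}v_q(\Delta_n)\log q\le By_0+\int_{y_0}^\infty A(y)\,\mathrm dy+o(n^2).\]
Since $\theta\ge1/4$, we have $k\ge\alpha n/2-O(1)$ and $wk\le\frac34\mu K$. Also $y_0/2\le n/3$ and $\mu y_0/2\le n/2$. Therefore
\[A(y_0/2)\ge(\mu+w)(\alpha-1)\Big(k-\frac{\alpha n}6\Big)+\sigma\alpha\mu\Big(2n+1-\frac n2\Big)\ge B-O(1).\]
As $A$ is convex, $By_0\le\int_0^{y_0}A(y)\,\mathrm dy+O(n)$. It remains to note that
\[\int_0^\infty A(y)\,\mathrm dy=\tfrac12(\mu+w)k^2H_{\alpha-1}+\tfrac12\sigma\alpha(2n+1)^2H^*_\mu\]
and $\frac12(\mu+w)k^2=2\theta\mu\alpha^2n^2+O(n)$.
\end{proof}

\begin{lemma}\label{Ari_II}
In Case II we have
\[\sum_{q\ne p}v_q(\Delta_n)\log q\ge-CNk_0\log(MS)-o(n^2).\]
\end{lemma}

\begin{proof}
Let $\psi$ be Chebyshev's function. Then
\[\sum_q\sum_{\nu\ge1}\min\{S,\lfloor k_0/q^\nu\rfloor\}\log q=\sum_{l=1}^S\psi(k_0/l)=k_0H_S+o(n).\]
By $(*)$ and Lemma \ref{Lem_binom}(1)--(2), each column has a common denominator whose logarithm is at most $k_0H_S+2k_0\log(MD)+o(n)$. There are $N$ columns, and $S\ge2$.
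\end{proof}

\section{Archimedean norm of the determinants}

\begin{lemma}\label{Arch}
In Case I we have
\[\log|\Delta_n|\le2\theta\mu\alpha^2\Big(\frac32-\log(4\theta\alpha)\Big)n^2+o(n^2).\]
In Case II we have $\log|\Delta_n|\le CNk_0+o(n^2)$.
\end{lemma}

\begin{proof}
In Case II every entry is $O(n2^{3k_0})$, by $(*)$ and Lemma \ref{Lem_binom}(3). This suffices, because $\log N!=O(n\log n)$.

In Case I, replace $e!\binom te$ by the monic Chebyshev polynomial of degree $e$ for $[-n,n]$. On that interval it is bounded by $2(n/2)^e$. By Markov's inequality, its derivatives of order less than $\alpha$ are bounded there by $n^{O(1)}(n/2)^e$. The first $\alpha$ Taylor coefficients of $F_j(c+T)$ are rational numbers of size $O(n)$, by \eqref{shift}. Stirling's formula therefore gives
\[\log|\Delta_n|\le(\mu+w)\sum_{e<k}\log\frac{(n/2)^e}{e!}+O(n\log n)=\frac{(\mu+w)k^2}2\Big(\frac32+\log\frac n{2k}\Big)+O(n\log n).\]
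Now substitute $k=2\theta\alpha n+O(1)$.
\end{proof}

\section{$p$-adic norm of the determinants}

\begin{lemma}\label{padic}
In Case I we have
\[v_2(\Delta_n)\ge8(1-\theta)\mu\alpha^2n^2-o(n^2).\]
In Case II we have
\[v_p(\Delta_n)\ge\frac{\mu K^2}{2(p-1)}-CNk_0\log(2M)-o(n^2).\]
\end{lemma}

\begin{proof}
Put $V_e(t)=\prod_{l=0}^{e-1}(t+\frac12+l)$ in Case I, and $V_e(t)=t^e$ in Case II. We use the forms $J$ instead of $J^*$, and the polynomials $V_e$ instead of $\binom te$. The determinant becomes
\[\Delta_n':=\Delta_n\prod_{e<k}e!^{\,\mu+wM}.\]
Only $O(1)$ of the forms $J_{m,c,\lambda}$ are missing from the matrix. Append each of them as a new row, together with a new column having $1$ in that row and $0$ elsewhere. This changes the determinant at most by a sign.

Let $\Omega(t):=\prod_{|c|\le n}(t-c)^\alpha$. For a function $\phi$ that is analytic at $-n,\dots,n$, put
\[I_l(\phi):=\sum_{|c|\le n}\Res_{t=c}\frac{V_l(t)\phi(t)}{\Omega(t)}\qquad(0\le l<K).\]
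This is a linear combination of the $K$ numbers $\phi^{(\lambda)}(c)/\lambda!$, with coefficients of $p$-adic order at least $-O(n)$. We have $I_l(V_e)=0$ for $l+e<K-1$, and $I_l(V_e)=1$ for $l+e=K-1$. The Taylor coefficients of $V_0,\dots,V_{K-1}$ form a confluent Vandermonde matrix, of determinant $\pm\mathcal V$, where
\[\mathcal V:=\prod_{l=0}^{2n}l!^{\,\alpha^2},\qquad v_p(\mathcal V)=\frac{K^2}{2(p-1)}+O(n\log n).\]
So the passage from the Taylor coefficients to the $I_l$ has determinant $\pm1/\mathcal V$.

Make this passage for each $m$. The $P_m$-columns are then supported on the rows $I_l(R_m)$ with $l\ge K-k$, where they form a block of determinant $\pm1$. Deleting these rows and columns leaves a square matrix $\mathbf A$ with
\[\Delta_n'=\pm\mathcal V^\mu\det\mathbf A.\]
The rows of $\mathbf A$ are the chosen auxiliary forms and the $I_l(R_m)$ with $l<K-k$. Its columns are the $Q$-columns and the $O(1)$ new columns. The new columns contribute at least $-O(n)$ to the order of each term of $\det\mathbf A$.

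Consider Case II. Here $I_l(t^b)\in\Z$ for all $b\ge0$, and $F_j(dt)$ is a fixed restricted series. So the entries $I_l(t^eF_j(dt))$ have order at least $-O(1)$. The entries of the auxiliary rows have order at least $-k\max_dv_p(dD)-O(1)$. Finally, $v_p(\Delta_n'/\Delta_n)\le Nk$. This proves the second assertion.

Consider Case I. Let $l<K-k$, $e<k$ and $\Phi=V_lV_e/\Omega$. Then $\deg\Phi\le-2$, so the residues of $\Phi$ add up to zero and the constant $\xi_j$ contributes nothing to $I_l(V_eF_j)$. The residue theorem, applied to $\Phi(t)(t+y+\frac12)^{1-j}$, gives
\[I_l(V_eF_j)=-\frac1{(j-1)!}\int_{\Z_2}\Phi^{(j-2)}\big(-y-\tfrac12\big)\,\mathrm dy.\]
We have
\[\Phi\big(-y-\tfrac12\big)=\pm2^K\,l!\,e!\,\binom yl\binom ye\prod_{|c|\le n}(2y+2c+1)^{-\alpha}.\]
The last product is a series $\sum_ba_by^b$ with $v_2(a_b)\ge b$. Applying Lemma \ref{Lem_volk} term by term, we get
\[v_2\big(I_l(V_eF_j)\big)\ge K+l+e-O(\log n).\]
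Summing over the rows and columns of $\mathbf A$, we find
\begin{align*}
v_2(\Delta_n)&\ge\frac{\mu K^2}2+\mu K(K-k)+\frac{\mu(K-k)^2}2+\frac{wk^2}2-\frac{(\mu+w)k^2}2-O(n\log n)\\
&=2\mu K(K-k)-O(n\log n).
\end{align*}
This is the first assertion.
\end{proof}

\section{Proofs of the main results}

As $\Delta_n$ is a nonzero rational number, we have $\log|\Delta_n|=\sum_qv_q(\Delta_n)\log q$. We insert the preceding estimates and let $n\to\infty$.

In Case I, Lemmas \ref{Ari_I}, \ref{Arch} and \ref{padic} give
\begin{equation}\label{key1}
\kappa\mu\alpha\le\sigma H^*_\mu,\qquad\text{where }\kappa:=4(1-\theta)\log2-\theta\Big(\frac32+H_{\alpha-1}-\log(4\theta\alpha)\Big).
\end{equation}
By Lemma \ref{Lem_values}(2), if $w\le3\mu$ and \eqref{key1} fails, then one of $\zeta_2(a+1),\dots,\zeta_2(S)$ is irrational.

In Case II, Lemmas \ref{Ari_II}, \ref{Arch} and \ref{padic}, together with \eqref{k0}, give
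\begin{equation}\label{key2}
\mu\alpha^2wM\le C\,(r\mu\alpha+\sigma M^2)^2\log(MS)
\end{equation}
for every choice of the parameters, with $C$ depending only on $p$ and $X$.

\begin{proof}[Proof of Theorem \ref{thm1}]
First take $\mu=w=1$. For $(a,\alpha)=(2,3)$ we have $\kappa\alpha>2.34>\sigma=2$. For $(a,\alpha)=(3,4)$ we have $\kappa\alpha=14\log2-\frac{20}3>3.03>\sigma=3$. So \eqref{key1} fails both times. Since $\zeta_2$ vanishes at even integers, we recover the known facts $j(3)=3$ and $j(5)=5$.

Now let $s\ge5$ be odd and let $\mu\ge1$. Take
\[a=s-2,\qquad w=2\mu,\qquad\sigma=s+3\mu-4,\qquad\alpha=\Big\lceil\frac{4\sigma H^*_\mu}{5\mu}\Big\rceil.\]
Then $\theta=1/3$. Since $H_{\alpha-1}-\log\alpha$ is less than Euler's constant,
\[\kappa>\frac83\log2-\frac13\Big(\frac32+0.5773-\log\frac43\Big)>\frac54.\]
Hence \eqref{key1} fails. As $\zeta_2(s-1)=0$, we obtain $j(s)\le S=\sigma+\alpha-1$. Thus
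\begin{equation}\label{gap}
j(s)-s<E_\mu(s):=3\mu-4+\frac{4H^*_\mu}{5\mu}(s+3\mu-4)\qquad\text{for every }\mu\ge1.
\end{equation}
The choice $\mu=1$ gives $j(s)<\frac95(s-1)$.

Put $z=\sqrt{s\log s}$. By induction, $H^*_\mu\le1+\frac12\log\mu$. For $\mu=\lceil z/\sqrt{15}\rceil$ this gives $E_\mu(s)\le(2\sqrt{3/5}+o(1))z$, and $2\sqrt{3/5}<1.55$.

It remains to find, for each $s\ge7$, some $\mu$ with $E_\mu(s)\le2z$. For $s\ge1000$ take $\mu=\lceil0.3z\rceil$. Since $(1+\frac12\log\mu)/\mu$ is decreasing, we get
\[\frac{E_\mu(s)}z\le0.9+\frac23\Big(1+\frac{1.6+\log\log s}{\log s}\Big)+\frac{0.96+1.2\log z}z.\]
The right-hand side decreases with $s$, and it is below $1.99$ at $s=1000$.

For $7\le s\le1000$, note that $E_\mu$ is affine in $s$ while $z$ is concave. So it is enough to check the endpoints of the following intervals. The values of $E_\mu$ are rounded up and those of $2z$ are rounded down.
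\[
\begin{array}{c|c|cc|cc}
\mu&[s_1,s_2]&E_\mu(s_1)&2z(s_1)&E_\mu(s_2)&2z(s_2)\\\hline
2&[7,30]&6.80&7.38&19.07&20.20\\
3&[30,50]&19.32&20.20&27.49&27.97\\
4&[50,70]&27.45&27.97&34.15&34.49\\
5&[70,100]&34.17&34.49&42.75&42.91\\
6&[100,135]&42.55&42.91&51.32&51.46\\
8&[135,210]&51.34&51.46&66.51&67.01\\
11&[210,400]&66.91&67.01&97.05&97.90\\
17&[400,1000]&97.46&97.90&165.18&166.22
\end{array}
\]
In each case $E_\mu\le2z$, as required.
\end{proof}

\begin{proof}[Proofs of Theorems \ref{thm2} and \ref{thm3}]
Choose $X$ and $\chi$ as in Lemma \ref{Lem_values}(1) for Theorem \ref{thm2}, and as in Lemma \ref{Lem_values}(3) for Theorem \ref{thm3}. In both cases the dimension to be bounded is
\[\varrho:=\dim_\Q\Span_\Q(1,\xi_s,\dots,\xi_{s+h})\le h+2.\]
Take $a=s$, $\alpha=w=\lfloor h/3\rfloor\ge h/5$ and $\mu\le w$. Then $\sigma\le S\le s+h\le2s$ and $r\le\varrho$. The implied constants below depend only on $p$ and $X$.

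If $s>\varrho w^2$, then $h^2/(s\log s)<25$, and \eqref{main} follows from $\varrho\ge1$.

If $\varrho w<s\le\varrho w^2$, take $M=1$ and $\mu=\lceil s/(\varrho w)\rceil\le w$. Then $s\le\varrho\mu w\le2s$, and \eqref{key2} gives $sw^2/\varrho\ll s^2\log s$. Hence $\varrho\gg h^2/(s\log s)$.

If $s\le\varrho w$, take $\mu=1$ and $M=\lceil\sqrt{\varrho w/s}\,\rceil$. Then $\sigma M^2\le8\varrho w$ and $\log(MS)\ll\log s$. Now \eqref{key2} gives $w^3\sqrt{\varrho w/s}\ll\varrho^2w^2\log s$. Hence $\varrho\gg h/(s\log^2s)^{1/3}$.

This proves \eqref{main} and Theorem \ref{thm3}. For $h=\lceil\sqrt{2c^{-1}s\log s}\,\rceil$ and large $s$, the right-hand side of \eqref{main} is at least $2$, so the interval contains an irrational value. Enlarging $C_p$ covers the finitely many remaining $s$. The last assertion of Theorem \ref{thm2} follows by applying \eqref{main} with both $s$ and $h$ replaced by $\lfloor s/2\rfloor$.
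\end{proof}

\begin{remark}\label{limit}
In an interval of length $h$, both $\mu$ and $\alpha$ are $O(h)$. To violate \eqref{key1} one needs $\mu\alpha\gg s\log(2\mu)$. So no choice of parameters in this construction gives intervals of length $o(\sqrt{s\log s})$.
\end{remark}

\end{document}
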